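\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title{Pairs of quadrics in 7 and 8 variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-singular intersection of two quadrics in $7$ variables has $O(B^{124/39+\varepsilon})$ integer points of size at most $B$. Square root cancellation corresponds to the exponent $7/2$, and the expected exponent is $3$. In $8$ variables the same argument gives an asymptotic formula with error term $O(B^{80/21+\varepsilon})$.
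\end{abstract}

\maketitle

\section{Introduction}

Let $Q_1,Q_2$ be quadratic forms in $n$ variables with integer coefficients, and suppose that $Q_1=Q_2=0$ defines a non-singular variety $V\subset\mathbb{P}^{n-1}$ of codimension two. For $n\geq 7$ one expects the number of integer zeros of size at most $B$ to have order $B^{n-4}$, unless there is a local obstruction. Birch \cite{B} obtained an asymptotic formula for $n\geq 14$, and Munshi \cite{M} reached $n\geq 11$ with his nested $\delta$-method (see \cite{Mo} for number fields). Heath-Brown and Pierce \cite{HP} treated split pairs in ten variables. Li, Rydin Myerson and Vishe \cite{LRV} covered all $n\geq 10$, and also $n=9$ under the Lindel\"of hypothesis. Recently Kim and Yeon \cite{KY} settled systems of $R$ forms in $4R+1$ variables. This includes the case $n=9$, which for diagonal pairs goes back to Cook \cite{C}.

Nine is a natural limit. The exponential sum attached to the problem has typical size $B^{n/2}$, and this is less than $B^{n-4}$ only if $n\geq 9$. Asymptotic formulae in eight variables have been proved for special singular pairs (see \cite{BM}), and the Hasse principle for non-singular pairs in eight variables is due to Heath-Brown \cite{H3}. In seven variables square root cancellation would give only $O(B^{7/2+\varepsilon})$, which misses the expected order by a factor $B^{1/2}$. The general dimension growth bound \cite{S} is $O(B^{4+\varepsilon})$.

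In this paper we pass the square root barrier by an explicit power of $B$. We assume no unproved hypothesis, and nothing about $V$ beyond non-singularity. Write $Q=(Q_1,Q_2)$, and for a Schwartz function $W$ on $\R^n$ put
$$
N(W;B)=\sum_{\substack{\x\in\Z^n\\ Q(\x)=0}}W\left(\frac{\x}{B}\right).
$$

\begin{theorem}\label{thm1}
Let $n=7$ or $8$, and let $V$ be non-singular of codimension two. Put
$$
\theta_7=\frac{124}{39}=3.179\ldots,\qquad \theta_8=\frac{80}{21}=3.809\ldots.
$$
Then for $B\geq 1$ and $\varepsilon>0$ we have
$$
N(W;B)=\mathfrak{S}J(W)B^{n-4}+O\left(\|W\|_kB^{\theta_n+\varepsilon}\right),
$$
where $k$ and the implied constant depend only on $Q$ and $\varepsilon$.
\end{theorem}

Here $\|W\|_k=\max_{|\mathbf{j}|\leq k}\sup_{\y}(1+|\y|)^k|W^{(\mathbf{j})}(\y)|$. The singular series and singular integral are
$$
\mathfrak{S}=\sum_{r=1}^\infty\;\sideset{}{^\star}\sum_{a\bmod r}S_r(a),\qquad J(W)=\int_{\R^2}I(v)\,\mathrm{d}v,
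$$
where $\star$ restricts $a=(a_1,a_2)$ by $(a_1,a_2,r)=1$, and
$$
S_r(a)=\frac{1}{r^{n}}\sum_{\bb\bmod r}e_r(a\cdot Q(\bb)),\qquad I(v)=\int_{\R^n}W(\y)e(v\cdot Q(\y))\,\mathrm{d}\y.
$$
As usual $e(x)=e^{2\pi ix}$ and $e_r(x)=e(x/r)$. We shall see that $\mathfrak S$ and $J(W)$ converge absolutely. Without the weight the result takes the following form.

\begin{theorem}\label{thm2}
Let $V$ be non-singular of codimension two, let $\mathcal{A}=\prod_{i=1}^n[c_i,d_i]$ be a box, and let $N(B)$ be the number of $\x\in\Z^n\cap B\mathcal{A}$ with $Q(\x)=0$. If $n=7$ then
$$
N(B)\ll B^{124/39+\varepsilon}.
$$
If $n=8$ then $N(B)=\mathfrak{S}J(\mathcal{A})B^4+O(B^{4-\delta})$ for some $\delta>0$, where $J(\mathcal{A})$ is the singular integral of the box, defined in Section~\ref{sharp}.
\end{theorem}

The bound in seven variables is our main result. We know of no earlier bound below $B^{7/2}$ that holds for every non-singular $V$, and ours closes $25/39$ of the gap between $7/2$ and $3$. It does fall short of the conjecture: for $n=7$ the error term in Theorem~\ref{thm1} exceeds the main term, so we obtain no asymptotic formula there.

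We now describe the method. After Poisson summation, the $\delta$-method leads to sums over the modulus $q$ of coefficients of $L$-functions attached to the hyperplane sections of $V$. For $n=7$ these belong to curves of genus two. Square root cancellation in $q$ would follow from a Riemann hypothesis, as in Hooley's work on cubes \cite{Ho}, and Wang \cite{W} has shown in that setting that a hypothetical large sieve inequality can serve instead. We obtain cancellation of this strength unconditionally, for moduli $p_1p_2$ with both primes of size $P$. For these the sum over the modulus is a square, apart from its diagonal. Thus it is bounded below, and its absolute value is controlled by its mean. The mean turns out to be the error term of the original problem in a smaller box, provided that we insert a third small prime in the modulus. The resulting recursion is a contraction, and it leaves only the diagonal, of size $P^{n-3}$.

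Fractions with such denominators give only an approximation to the circle method. They cover the torus $\Omega=P^6/B^4$ times over at the scale $B^{-2}$, with fluctuations of relative size $\Omega^{-1/2}$. To use this we need to know that large values of the exponential sum are rare. The moment bound of Kim and Yeon corresponds to the estimate $\kappa^{-4}$ for the measure of the set where the sum exceeds $(B\kappa)^{n/2}$. We prove the estimate $\kappa^{-6}$ on the minor arcs, by showing that the dilates of this set by different primes hardly overlap. The approximation then costs $B^{n/2}\Omega^{n/12-1}$, and balancing this against $P^{n-3}$ gives $\theta_n$. If large values caused no loss at all, the balance for $n=7$ would occur at $B^{22/7}$. So a further idea is needed to reach the exponent $3$.

Several ingredients have well known antecedents. The circle method with overlapping arcs and a free choice of moduli is due to Jutila \cite{J}. The idea of taking factorable moduli in it, to create a bilinear structure, is Munshi's \cite{M2}; see also \cite{BL}. The self-improving exponent in Section~\ref{error} is modelled on Heath-Brown's proof of the quadratic large sieve \cite{H1}. The accumulation of fractions along rational lines, which we meet in Section~\ref{main}, and character sums like those of Section~\ref{char}, are studied in \cite{HP}, \cite{V} and \cite{LRV}. Bounds for theta sums in terms of lattices, as in Lemma~\ref{weyl}, are standard (see \cite{KY} and its references). The only deep result we use is Weil's bound for character sums in one variable.

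\section{Factorable moduli and Poisson summation}

Let $M_i$ be the Hessian matrix of $Q_i$, let $M(a)=a_1M_1+a_2M_2$, and let $F(a)=\det M(a)$. Non-singularity of $V$ means that the binary form $F$ has $n$ distinct roots in $\mathbb{P}^1(\mathbb{C})$ (see \cite[Proposition~2.1]{R}). After a unimodular change of basis of the pencil we may suppose that $\det M_2\neq 0$. With $\T^2=\R^2/\Z^2$ we have
$$
N(W;B)=\int_{\T^2}S(\alpha)\,\mathrm{d}\alpha,\qquad S(\alpha)=\sum_{\x\in\Z^n}W\left(\frac{\x}{B}\right)e(\alpha\cdot Q(\x)).
$$
We wish to estimate
$$
E(W;B)=N(W;B)-\mathfrak{S}J(W)B^{n-4}.
$$
This is linear in $W$. If $W_\tau(\y)=W(\y/\tau)$ then $J(W_\tau)=\tau^{n-4}J(W)$, so that $E(W_\tau;B)=E(W;\tau B)$.

Throughout, $\varepsilon>0$ is small and $B$ is large in terms of $\varepsilon$ and $Q$. Implied constants may depend on $\varepsilon$ and $Q$. In a bound for a quantity which is linear in $W$, they also contain a factor $\|W\|_k$, with $k$ independent of $B$ and $W$. We write $X\lesssim Y$ for $X\ll B^{c\varepsilon}Y$ with an absolute constant $c$. A quantity is negligible if it is $O_A(B^{-A})$ for every $A$. The symbol $|\cdot|$ denotes the maximum norm.

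For square-free $q$, let $A_q(W;B)$ be the mean of $S(a/q)$ over all $a\bmod q$ with $(a_1,a_2,q)=1$. Thus
$$
A_q(W;B)=\sum_{\x\in\Z^n}g_q(Q(\x))W\left(\frac{\x}{B}\right),
$$
where $g_q=\prod_{p|q}g_p$ and, for $m\in\Z^2$,
$$
g_p(m)=\begin{cases}1&\text{if $p|m$},\\ -1/(p^2-1)&\text{otherwise}.\end{cases}
$$
Put $\gamma=31/39$ if $n=7$ and $\gamma=16/21$ if $n=8$. Then
\begin{equation}\label{balance}
\theta_n=(n-3)\gamma=\frac n2+(6\gamma-4)\left(\frac{n}{12}-1\right).
\end{equation}
Our moduli are $q=dp_1p_2$. Here $d$ is fixed and is either $1$ or a prime, while $p_1,p_2$ are distinct members of a set $\PP$ of primes in $[P,2P]$. We require that
\begin{equation}\label{params}
B^\gamma\leq P\leq B^{\gamma+2\varepsilon},\qquad \#\PP\geq PB^{-2\varepsilon},\qquad d\leq B^{2\varepsilon}.
\end{equation}
Let $\Av$ denote the average over the ordered pairs $p_1\neq p_2$. The next result, proved in Section~\ref{main}, says that a typical $A_q$ approximates the error term.

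\begin{proposition}\label{approx}
Under the conditions \eqref{params} we have
$$
\Av\sup_{1\leq\tau\leq 4}\left|A_{dp_1p_2}(W;\tau B)-E(W;\tau B)\right|\lesssim B^{\theta_n}.
$$
\end{proposition}

To dualize $A_q$ we introduce the character sum
$$
C_p(\uu)=\sum_{\bb\bmod p}g_p(Q(\bb))e_p(\uu\cdot\bb),
$$
and we set $C_1(\uu)=1$. With $h=\#\PP$ let
$$
D(\uu)=\Av C_{p_1}(\uu)C_{p_2}(\uu),\qquad D_0(\uu)=\frac{1}{h(h-1)}\sum_{p\in\PP}C_p(\uu)^2.
$$

\begin{lemma}\label{poisson}
Let $U=dP^2/B$. Then
\begin{equation}\label{dual}
\Av A_{dp_1p_2}\left(W;\frac{p_1p_2}{P^2}B\right)=\frac{1}{U^n}\sum_{\uu\in\Z^n}C_d(\uu)D(\uu)\widehat{W}\left(\frac{\uu}{U}\right).
\end{equation}
Moreover $D(\uu)$ is real, and
\begin{equation}\label{positive}
|D(\uu)|\leq D(\uu)+2D_0(\uu).
\end{equation}
\end{lemma}

For $p\nmid c$ we have $g_p(Q(c\bb))=g_p(Q(\bb))$, and hence $C_p(c\uu)=C_p(\uu)$. Taking $c=-1$ shows that $C_p(\uu)$ is real. By this invariance and the Chinese remainder theorem,
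$$
\sum_{\bb\bmod q}g_q(Q(\bb))e_q(\uu\cdot\bb)=\prod_{p|q}C_p(\uu).
$$
Poisson summation modulo $q=dp_1p_2$ now gives \eqref{dual}, because the ratio of $q$ to the length $p_1p_2B/P^2$ is $U$ for every pair. Finally $D+D_0$ is a positive multiple of $(\sum_pC_p(\uu))^2$, so $|D|\leq (D+D_0)+D_0$. This proves the lemma.

\section{The character sum}\label{char}

We need a uniform bound for $C_p(\uu)$, and a better one outside a set of codimension two.

\begin{lemma}\label{charsum}
For all $p$ and $\uu$ we have $C_p(\uu)\ll p^{(n-1)/2}$. There are coprime non-zero polynomials $f_1,f_2\in\Z[\uu]$, depending only on $Q$, such that
$$
C_p(\uu)\ll p^{(n-2)/2}
$$
unless $p$ divides both $f_1(\uu)$ and $f_2(\uu)$.
\end{lemma}

We may assume that $p$ is large. Then $F$ has $n$ distinct roots $t$ over $\overline{\mathbb{F}}_p$. At each of them $M(t)$ has rank $n-1$, and the corresponding kernel vectors $\mathbf{e}_t$ form a basis. Let
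$$
F_\uu(t)={}^t\uu\,(\mathrm{adj}\,M(t))\,\uu,
$$
a binary form of degree $n-1$. At a root $t$ of $F$ its value is a non-zero constant times $(\uu\cdot\mathbf{e}_t)^2$. So $\uu\mapsto F_\uu$ has finite fibres, and $F_\uu=0$ only for $\uu=\mathbf 0$. The same statements hold over $\mathbb{C}$. We have
$$
(p^2-1)C_p(\uu)=\sum_{t\in\mathbb{P}^1(\mathbb{F}_p)}T(t),\qquad T(t)=\sum_{c\in\mathbb{F}_p^\times}\sum_{\bb\bmod p}e_p(c\,t\cdot Q(\bb)+\uu\cdot\bb).
$$
Let $\chi$ be the quadratic character modulo $p$. If $F(t)\neq 0$, completing the square and summing over $c$ gives
$$
T(t)=\begin{cases}p^4\chi(-F_\uu(t))&\text{if $n=7$},\\
p^4\chi(F(t))\left(p\,\mathbf{1}_{F_\uu(t)=0}-1\right)&\text{if $n=8$}.\end{cases}
$$
If $F(t)=0$ then $T(t)$ vanishes unless $\uu\cdot\mathbf{e}_t=0$. In that case we write $\uu=M(t)\mathbf{v}$ and $R_t(\uu)=t\cdot Q(\mathbf{v})$. This is a non-degenerate quadratic form on the hyperplane $\uu\cdot\mathbf{e}_t=0$, and
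$$
|T(t)|=p^{(n+1)/2}\Bigl|\sum_{c\in\mathbb{F}_p^\times}\chi(c)^{n-1}e_p(-\bar{c}R_t(\uu))\Bigr|\leq p^5.
$$
For $n=7$ this improves to $p^4$ if $R_t(\uu)\neq 0$.

Suppose $n=8$. If $p\nmid\uu$ then $F_\uu$ has at most seven roots, so $\sum_tT(t)\ll p^5$. If $p|\uu$ then Weil's bound for $\sum_t\chi(F(t))$ gives $\sum_tT(t)\ll p^{11/2}$. The lemma holds with $f_1=u_1$ and $f_2=u_2$.

Suppose $n=7$. Then $\sum_tT(t)\ll p^5$ in all cases. Call $\uu$ special if, over the algebraic closure, either $F_\uu$ is the square of a cubic form, or $\uu\cdot\mathbf{e}_t=0$ and $R_t(\uu)=0$ for some root $t$ of $F$. If $\uu$ is not special then Weil's bound gives $\sum_tT(t)\ll p^{9/2}$. Over $\mathbb{C}$ the two kinds of special vectors form sets of dimension at most $4$ and $5$, and their union is a constructible set defined over $\Q$. So it lies in the common zero set of two coprime polynomials $f_1,f_2\in\Z[\uu]$. This inclusion is a first order statement, and therefore persists over $\overline{\mathbb{F}}_p$ for all large $p$. Lemma~\ref{charsum} follows.

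\begin{lemma}\label{diagonal}
Assume \eqref{params}. For $P^{1/2}\leq Z\leq B$ we have
$$
\sum_{|\uu|\leq Z}D_0(\uu)\lesssim P^{n-3}Z^n.
$$
\end{lemma}

There are $O(Z^{n-2})$ vectors $|\uu|\leq Z$ with $f_1(\uu)=f_2(\uu)=0$. For any other $\uu$, only $O(1)$ primes of $\PP$ divide both values. So there are $O(PZ^{n-2}+Z^n)=O(Z^n)$ exceptional pairs $(p,\uu)$ in Lemma~\ref{charsum}. Hence $\sum_p\sum_\uu C_p(\uu)^2\ll P^{n-1}Z^n$, and it remains to divide by $h(h-1)$.

\section{The exponential sum}

Put $\omega_i=(\mathrm{adj}\,M_2)M_i$. Then $\omega_2$ is a non-zero scalar and $\omega_1$ is an integer matrix with distinct eigenvalues. So $K=\Q[\omega_1]$ is a product of number fields $K_j$, whose degrees $n_j$ add up to $n$. Let $\OO=\prod\OO_j$ be its ring of integers. The space $\Q^n$ is a free $K$-module of rank one, and we identify it with $K$ in such a way that $\Z^n\subset\OO$. For $\alpha\in\R^2$ we write
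$$
\alpha^\flat=\alpha_1\omega_1+\alpha_2\omega_2\in K\otimes\R,
$$
and we use the same symbol for its projection to any product of factors. On such a product $|z|$ means $\max|\sigma z|$, where $\sigma$ runs over the homomorphisms to $\mathbb{C}$. Any two of the $n$ linear forms $\alpha\mapsto\sigma\alpha^\flat$ are linearly independent.

Let $\lambda_1$ be the first minimum of the lattice
\begin{equation}\label{lattice}
\left\{\left(z/B,\;B(\alpha^\flat z-y)\right):z,y\in\OO_j\right\},
\end{equation}
and define
$$
\kappa_j(\alpha)=\max\{1,1/\lambda_1\},\qquad \kappa(\alpha)=\prod_j\kappa_j(\alpha)^{n_j/n}.
$$
These are functions on $\T^2$. If $1<\rho\leq\kappa_j(\alpha)$, there are $z,y\in\OO_j$ with
\begin{equation}\label{cusp}
z\neq 0,\qquad |z|\leq B/\rho,\qquad |\alpha^\flat z-y|\leq 1/(\rho B).
\end{equation}
In particular $\kappa_j(\alpha)\leq B$.

\begin{lemma}\label{weyl}
We have $S(\alpha)\ll (B\kappa(\alpha))^{n/2}$.
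\end{lemma}

We square, write the two variables as $\x+\z$ and $\x$, and apply Poisson summation in $\x$. This gives
\begin{align*}
|S(\alpha)|^2&\ll_A B^n\sum_{\z,\mathbf{k}\in\Z^n}\left(1+|\z|/B+B|M(\alpha)\z-\mathbf{k}|\right)^{-nA}\\
&\ll_A B^n\prod_j\sum_{z,y\in\OO_j}\left(1+|z|/B+B|\alpha^\flat z-y|\right)^{-A}.
\end{align*}
The lattice \eqref{lattice} has covolume $\asymp 1$ and is stable under $\OO_j$. So its successive minima satisfy $\lambda_1\asymp\lambda_{n_j}$ and $\lambda_{n_j+1}\asymp\lambda_{2n_j}$, and Minkowski's second theorem gives $\lambda_{2n_j}\gg 1$. For $R\geq 1$ it therefore has $O(R^{2n_j}\kappa_j(\alpha)^{n_j})$ points of norm at most $R$. The lemma follows on taking $A$ large.

Next we consider rational approximations. To a representation $\alpha=a/r+\beta$, with $(a_1,a_2,r)=1$ and $\beta\in\R^2$, we attach the level
$$
Y=r(1+B^2|\beta|).
$$
Let $\MM(Z)$ be the set of $\alpha\in\T^2$ having a representation of level at most $Z$. It has measure $O(Z^3B^{-4})$, and the representation is unique modulo $\Z^2$ if $Z\leq B/2$. Let $K'$ be a product of some of the $K_j$, of degree $m$, with ring of integers $\OO'$. Put $\mathfrak{d}=\{z\in\OO':a^\flat z\in r\OO'\}$, and define $X$ by
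\begin{equation}\label{defX}
[\OO':\mathfrak{d}]\prod_{\sigma:K'\to\mathbb{C}}\left(1+B^2|\sigma\beta^\flat|\right)=\frac{Y^m}{X}.
\end{equation}

\begin{lemma}\label{defect}
We have $1\ll X\ll Y$. Also, for $Z\geq 1$,
$$
\sum_r\;\sideset{}{^\star}\sum_{a\bmod r}\;\int_{Y\leq Z}X\,\mathrm{d}\beta\ll Z^{3+\varepsilon}B^{-4}.
$$
\end{lemma}

We have $X=X_0X_\infty$, where
$$
X_0=[\OO':a^\flat\OO'+r\OO'],\qquad X_\infty=\prod_\sigma\frac{1+B^2|\beta|}{1+B^2|\sigma\beta^\flat|}.
$$
Let $p|r$, and extend the $p$-adic valuation $v$ to $\overline{\Q}$. Then
$$
v(X_0)=\sum_\sigma\min\{v(\sigma a^\flat),v(r)\}.
$$
As $p\nmid a$, the smaller of any two of the $v(\sigma a^\flat)$ is at most the valuation of the determinant of the two linear forms. These determinants are fixed and non-zero, and the norm of $a^\flat$ from $K$ is a fixed multiple of $F(a)$. Hence $X_0\ll (r,F(a))$. Since $F$ has non-zero discriminant, it has $O(s^{1+\varepsilon})$ primitive zeros modulo any $s$. It follows that $\sum^\star_aX_0\ll r^{2+\varepsilon}$.

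Similarly $|\sigma\beta^\flat|\asymp|\beta|$ for all $\sigma$ with at most one exception, so
$$
1\ll X_\infty\ll\frac{1+B^2|\beta|}{1+B^2\min_\sigma|\sigma\beta^\flat|}.
$$
Thus $1\ll X\ll Y$, and the integral of $X_\infty$ over $1+B^2|\beta|\leq Z/r$ is $O((Z/r)^2B^{-4}\log 2Z)$. Summing over $r\leq Z$ proves Lemma~\ref{defect}.

We can now bound the frequency of large values on the minor arcs
$$
\mathfrak{m}=\T^2\setminus\MM(B^{1-\varepsilon}).
$$

\begin{proposition}\label{large}
For $\kappa\geq 1$ we have
$$
\meas\{\alpha\in\mathfrak{m}:\kappa(\alpha)\geq\kappa\}\lesssim\kappa^{-6}.
$$
\end{proposition}

It suffices to treat the set $\mathcal{E}$ of $\alpha\in\mathfrak{m}$ with $\rho_j\leq\kappa_j(\alpha)<2\rho_j$ for all $j$, where the $\rho_j\geq 1$ are given powers of two with $\prod\rho_j^{n_j}\gg\kappa^n$. We regard $\mathcal E$ as a subset of $[0,1)^2$. Number the fields so that $\rho_1\geq\rho_2\geq\cdots$, and let $l$ be least such that
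$$
K'=K_1\times\dots\times K_l
$$
has degree $m\geq 3$. Then $m_0=n_1+\dots+n_{l-1}\leq 2$. Put
$$
\rho=\prod_{j\leq l}\rho_j^{n_j/m},\qquad \Pi=\rho_l^{3-m_0}\prod_{j<l}\rho_j^{n_j}.
$$
If each $\rho_j$ is listed $n_j$ times, then $\rho$ is the geometric mean of the $m$ largest entries and $\Pi$ is the product of the three largest. So $\rho\gg\kappa$ and $\Pi\gg\kappa^3$, and it is enough to prove that $\meas\mathcal{E}\lesssim\rho^{-6}+\Pi^{-2}$.

We use the following observation twice. Take some of the fields $K_j$, of total degree at most two, and positive numbers $Z_j,\delta_j$. Consider the $\xi\in\T^2$ such that each of these fields contains integers $z\neq 0$ and $y$ with $|z|\leq Z_j$ and $|\xi^\flat z-y|\leq\delta_j$. They form a set of measure
\begin{equation}\label{two}
\ll\prod_j(Z_j\delta_j)^{n_j}.
\end{equation}
Indeed $\omega_1,\omega_2$ span the product of these fields. So for each of the $O(\prod Z_j^{n_j})$ choices of the $z$, the map $\xi\mapsto\xi^\flat z$ is a surjective homomorphism from $\T^2$ to $\prod (K_j\otimes\R)/\OO_j$, and preserves Haar measure.

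If $\rho_l\leq B^\varepsilon$, we apply \eqref{two} to the fields with $j<l$ and $\rho_j>1$, and obtain $\meas\mathcal{E}\lesssim\Pi^{-2}$. So suppose that $\rho_l>B^\varepsilon$. For each $\alpha\in\mathcal{E}$ choose $z,y\in\OO'$ whose components satisfy \eqref{cusp} with $\rho_j$ in place of $\rho$, taking the first such pair in a fixed enumeration. Let $\eta=y/z\in K'$. We split $\mathcal{E}$ into the part $\mathcal{E}_1$ where $\eta\in\Q\omega_1+\Q\omega_2$, and the remaining part $\mathcal{E}_2$.

Let $\alpha\in\mathcal{E}_1$. Write $\eta=(a/r)^\flat$ in lowest terms, and $\alpha=a/r+\beta$. Then $z\in\mathfrak{d}$ and $\beta^\flat z=\alpha^\flat z-y$. So \eqref{defX} and \eqref{cusp} give
$$
\frac{Y^m}{X}\leq\prod_\sigma|\sigma z|\left(1+B^2|\sigma\beta^\flat|\right)\leq\left(\frac{2B}{\rho}\right)^m.
$$
Since $X\ll Y$ and $m\geq 3$, we get $Y^{2/3}\ll B/\rho$. But $Y>B^{1-\varepsilon}$ because $\alpha\in\mathfrak{m}$, and so $\rho\lesssim B^{1/3}$. Since $X\gg 1$, the same inequality gives $X\gg(Y\rho/B)^3$. We apply Lemma~\ref{defect} in each of the $O(\log B)$ dyadic ranges of $Y$, and conclude that
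$$
\meas\mathcal{E}_1\lesssim B^{-1}\rho^{-3}\lesssim\rho^{-6}.
$$

To treat $\mathcal{E}_2$ we dilate it. Let $T=\rho_l^2/8$. Call a prime $s\in(T,2T]$ admissible for $\alpha$ if it does not divide the norm $\mathrm{N}z$. As $0<|\mathrm{N}z|\leq B^m$, every $\alpha\in\mathcal{E}_2$ has $\gg T/\log T$ admissible primes. For such a prime write
$$
s\alpha=\xi+b,\qquad \xi\in[0,1)^2,\quad b\in\{0,\dots,s-1\}^2.
$$
With $y'=sy-b^\flat z$, the components in $K_j$ satisfy
\begin{equation}\label{dilate}
z\neq 0,\qquad |z|\leq B/\rho_j,\qquad |\xi^\flat z-y'|\leq 2T/(\rho_jB)\qquad (j\leq l).
\end{equation}
By \eqref{two}, $\xi$ lies in a set $\Gamma$ of measure $O(\prod_{j<l}(T/\rho_j^2)^{n_j})$. We claim that each $\xi$ arises from only $O(1)$ pairs $(s,b)$.

If $(z,y')$ and $(\tilde z,\tilde y')$ both satisfy \eqref{dilate}, then every component of $z\tilde y'-\tilde zy'$ is an algebraic integer whose conjugates have modulus at most $4T/\rho_j^2\leq 1/2$. So it vanishes. Hence
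$$
\eta'=y'/z=s\eta-b^\flat
$$
is determined by $\xi$. Fix a linear map $\pi:K'\to\Q^{m-2}$ with kernel $\Q\omega_1+\Q\omega_2$ and $\pi(\OO')\subset\Z^{m-2}$. Then $\pi(\eta')=s\pi(\eta)$ is non-zero, and $(\mathrm{N}z)\pi(\eta)$ is an integer vector of size $O(B^m)$. So the first non-zero coordinate of $\pi(\eta')$ has numerator $O(B^{m+2})$, and this numerator is divisible by $s$. As $s>B^{\varepsilon}$, there are $O(1)$ possibilities for $s$. If $b$ and $\tilde b$ occur with the same $s$, then $(b-\tilde b)^\flat=s(\eta-\tilde\eta)$. Both norms are prime to $s$, so $(b-\tilde b)^\flat\in s\OO'$. For large $s$ the elements $\omega_1,\omega_2$ are independent in $\OO'/s\OO'$, whence $b=\tilde b$. This proves the claim.

For fixed $s$ and $b$ the map $\alpha\mapsto\xi$ multiplies areas by $s^2$. Consequently
$$
\frac{T}{\log T}\meas\mathcal{E}_2\ll\sum_s\meas\{\alpha\in\mathcal{E}_2:\text{$s$ is admissible}\}\ll\frac{\meas\Gamma}{T^2}.
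$$
Thus $\meas\mathcal{E}_2\lesssim\Pi^{-2}$, and Proposition~\ref{large} is proved.

\section{The error term}\label{error}

We now deduce Theorem~\ref{thm1} from Proposition~\ref{approx}. Let $\nu$ be the infimum of the exponents $\nu'$ for which there are $c$ and $k$ such that
$$
|E(W;B)|\leq c\|W\|_kB^{\nu'}
$$
for all Schwartz functions $W$ and all $B\geq 1$. Clearly $\nu\leq n$. We assume that $\nu>\theta_n$ and derive a contradiction.

Given a large $B$, choose a prime $d\in[B^\varepsilon,2B^\varepsilon]$, and put
$$
H=B^{\varepsilon^2},\qquad B_1=\frac{B}{dH}.
$$
By Chebyshev's estimate and the pigeonhole principle, there is a $P\in[B^\gamma,2B^\gamma]$ such that the set $\PP$ of primes in $[P,P(1+B^{-\varepsilon})]$ has at least $PB^{-3\varepsilon/2}$ elements. The conditions \eqref{params} hold for $(B,d)$, and also with $(B_1,1)$ in its place. Let $\tau=p_1p_2/P^2$ and $U=dP^2/B$.

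As $\tau-1\ll B^{-\varepsilon}$, we have $\|W_\tau-W\|_k\ll B^{-\varepsilon}\|W\|_{k+1}$. So
$$
E(W;\tau B)-E(W;B)=E(W_\tau-W;B)\ll B^{\nu+\varepsilon^2-\varepsilon}.
$$
Together with Proposition~\ref{approx} and \eqref{dual} this gives
\begin{equation}\label{first}
E(W;B)=\frac{1}{U^n}\sum_{\uu}C_d(\uu)D(\uu)\widehat{W}\left(\frac{\uu}{U}\right)+O\left(B^{\theta_n+O(\varepsilon)}+B^{\nu+\varepsilon^2-\varepsilon}\right).
\end{equation}
The terms with $|\uu|>HU$ are negligible. Let $W_0(\y)=\exp(-\pi\,\y\cdot\y)$, which is positive and is its own Fourier transform. By Lemma~\ref{charsum} and \eqref{positive}, the other terms contribute
\begin{equation}\label{second}
\ll d^{(n-1)/2}H^n\cdot\frac{1}{(HU)^n}\sum_{\uu\in\Z^n}\bigl(D(\uu)+2D_0(\uu)\bigr)W_0\left(\frac{\uu}{HU}\right).
\end{equation}

In the part containing $D_0$ we may restrict to $|\uu|\leq H^2U$. Since $2/3<\gamma<1$, we have $P^{1/2}\leq H^2U\leq B$. So by Lemma~\ref{diagonal} and \eqref{balance} this part of \eqref{second} is $\lesssim P^{n-3}\lesssim B^{\theta_n}$.

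The part containing $D$ has no absolute values, and so we can undo the Poisson summation. We have $HU=P^2/B_1$. Applying \eqref{dual} and then Proposition~\ref{approx}, both with $(B_1,1)$ in place of $(B,d)$, we find that
\begin{align*}
\frac{1}{(HU)^n}\sum_{\uu}D(\uu)W_0\left(\frac{\uu}{HU}\right)&=\Av A_{p_1p_2}(W_0;\tau B_1)\\
&=\Av E(W_0;\tau B_1)+O\left(B^{\theta_n+O(\varepsilon)}\right).
\end{align*}
By the definition of $\nu$ the last average is $O((B/d)^{\nu+\varepsilon^2})$. Returning to \eqref{first} we obtain
$$
E(W;B)\ll B^{\nu-\varepsilon(\nu-(n-1)/2)+(n+1)\varepsilon^2}+B^{\theta_n+O(\varepsilon)}+B^{\nu+\varepsilon^2-\varepsilon}.
$$
Here the constant in $O(\varepsilon)$ is absolute, and $\nu>\theta_n>(n-1)/2$. So for small $\varepsilon$ all three exponents are less than $\nu$. This contradicts the definition of $\nu$, and Theorem~\ref{thm1} follows.

\section{The main term}\label{main}

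It remains to prove Proposition~\ref{approx}. The main term will appear because our fractions keep away from the rational points with small denominator. We first evaluate $S(\alpha)$ near those points.

\begin{lemma}\label{major}
The series $\mathfrak{S}$ and the integral $J(W)$ converge absolutely. For $1\leq Z\leq B^{1-\varepsilon}$ we have
$$
\int_{\MM(Z)}S(\alpha)\,\mathrm{d}\alpha=\mathfrak{S}J(W)B^{n-4}+O\left(B^{n-4}Z^{3-n/2+\varepsilon}\right)
$$
and
$$
\int_{\MM(Z)\setminus\MM(Z/2)}|S(\alpha)|^2\,\mathrm{d}\alpha\ll B^{2n-4}Z^{3-n+\varepsilon}.
$$
\end{lemma}

Let $\alpha=a/r+\beta$ have level $Y\leq B^{1-\varepsilon}$, and apply Poisson summation modulo $r$. The frequency $\uu$ carries the integral of $W(\y)e(B^2\beta\cdot Q(\y)-B\uu\cdot\y/r)$. If $\uu\neq\mathbf 0$ and $|\y|\leq B^{\varepsilon/2}|\uu|^{1/2}$, then the phase has gradient $\gg B|\uu|/r\geq B^\varepsilon|\uu|$ and second derivatives $O(B/r)$. By partial integration in this range, and the decay of $W$ outside it, the non-zero frequencies are negligible. So
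$$
S(\alpha)=B^nS_r(a)I(B^2\beta)+O(B^{-A}).
$$
For any representation, of whatever level, squaring and differencing give
$$
|S_r(a)|^2\leq r^{-n}\#\{\z\bmod r:M(a)\z\equiv\mathbf 0\bmod r\}\ll[\OO:\mathfrak{d}]^{-1}
$$
and
$$
|I(v)|^2\ll\int_{K\otimes\R}(1+|z|+|v^\flat z|)^{-A}\,\mathrm{d}z\ll\prod_\sigma(1+|\sigma v^\flat|)^{-1}.
$$
Here we have taken $K'=K$ and used that $\Z^n$ has fixed index in $\OO$. By \eqref{defX} we get $|S_r(a)I(B^2\beta)|^2\ll XY^{-n}$. As $X^{1/2}\ll X$ and $n/2>3$, all the assertions now follow from Lemma~\ref{defect} on dividing the range of $Y$ dyadically.

We turn to Proposition~\ref{approx}. A smooth function $f$ satisfies $\sup_{[1,4]}|f|\leq|f(1)|+\int_1^4|f'|$. Since $A_q$ and $E$ are linear in the weight, it suffices to prove the estimate at $\tau=1$, and then to apply it to $W$ and to $\partial W_\tau/\partial\tau$. So we must show that
\begin{equation}\label{goal}
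\Av b_q\bigl(A_q(W;B)-E(W;B)\bigr)\lesssim B^{\theta_n}
\end{equation}
for any complex numbers $|b_q|\leq 1$, where $q=dp_1p_2$. Put
$$
b=\Av b_q,\qquad \Delta=B^{2+\varepsilon},\qquad L=\frac{B^2}{P^2},\qquad \Omega=\frac{P^6}{B^4}.
$$
Note that $1<L<B$ and $\Omega>1$. Fix an even Schwartz function $\psi$ on $\R^2$ whose Fourier transform has compact support and equals $1$ near the origin. Let
$$
G(\alpha)=\Av\frac{b_q}{\prod_{p|q}(p^2-1)}\sum_{\substack{a\in\Z^2\\(a_1,a_2,q)=1}}\Delta^2\psi\left(\Delta\left(\alpha-\frac aq\right)\right).
$$
The Fourier coefficient of $G$ at $m\in\Z^2$ is $\widehat\psi(m/\Delta)\Av b_qg_q(m)$. Hence $\int SG$ differs negligibly from $\Av b_qA_q(W;B)$, and \eqref{goal} reduces to
\begin{equation}\label{goal2}
\int_{\T^2}S(\alpha)(b-G(\alpha))\,\mathrm{d}\alpha-b\,\mathfrak{S}J(W)B^{n-4}\lesssim B^{\theta_n}.
\end{equation}

\begin{lemma}\label{kernel}
The function $G$ is negligible on $\MM(LB^{-3\varepsilon})$, and
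\begin{equation}\label{L2}
\int_{\T^2}|b-G(\alpha)|^2\,\mathrm{d}\alpha\lesssim\Omega^{-1}.
\end{equation}
There is a function $\Xi\geq 1$ on $\T^2$ such that $|b-G|\lesssim\Xi$,
\begin{equation}\label{tail}
\meas\{\alpha:\Xi(\alpha)\geq t\}\ll\Omega^{-1}t^{-3}\qquad(t\geq 2),
\end{equation}
and
\begin{equation}\label{local}
\int_{\MM(Z)}\Xi(\alpha)^2\,\mathrm{d}\alpha\lesssim(Z^3+L^2Z^2)B^{-4}\qquad(1\leq Z\leq B).
\end{equation}
\end{lemma}

Suppose that $\alpha=a/r+\beta$ has level at most $LB^{-3\varepsilon}$. We have $r<q\leq 4B^{2\varepsilon}P^2$. So the distance from $\alpha$ to a point with exact denominator $q$ is at least
$$
\frac{1}{rq}-\frac{1}{rP^2B^{3\varepsilon}}\geq\frac{1}{2rq}\geq B^{-2}.
$$
This gives the first assertion.

If $0<|m|\ll\Delta$, then the number $j$ of primes of $\PP$ dividing $m$ is bounded, and
$$
\Av|g_q(m)|\lesssim P^{-2}\mathbf{1}_{j\geq 2}+P^{-3}\mathbf{1}_{j\geq 1}+P^{-4}.
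$$
For $i=0,1,2$ there are $\lesssim B^4P^{-i}$ such vectors $m$ with $j\geq i$. So \eqref{L2} follows from Parseval's identity.

For the pointwise bound consider the lattice
$$
\left\{\left(q/P^2,\;L(a-q\alpha)\right):q\in\Z,\ a\in\Z^2\right\},
$$
of covolume $\Omega^{-1}$, with successive minima $\lambda_1,\lambda_2,\lambda_3$. The terms of $G(\alpha)$ with $|\alpha-a/q|>B^{-2}$ are negligible. Each of the others has size $\lesssim\Omega^{-1}$, and corresponds to a primitive lattice point of norm at most $4B^{2\varepsilon}$. There are at most two such points if $\lambda_2>4B^{2\varepsilon}$. Otherwise their number is
$$
\lesssim\frac{1}{\lambda_1\lambda_2}\left(1+\frac{1}{\lambda_3}\right)\ll\Omega(1+\lambda_3).
$$
So $G(\alpha)\lesssim 1+\lambda_3$. The dual lattice consists of the vectors $(P^2(c\cdot\alpha-c_0),c/L)$ with $c_0\in\Z$ and $c\in\Z^2$. If $\mu$ is its first minimum then $\lambda_3\ll1/\mu$, and we take $\Xi(\alpha)=\max\{1,1/\mu\}$.

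If $\Xi(\alpha)\geq t\geq 2$, there are $c$ and $c_0$ with
\begin{equation}\label{line}
0<|c|\leq L/t,\qquad |c\cdot\alpha-c_0|\leq 1/(tP^2).
\end{equation}
The measure of such $\alpha$ is $O(L^2t^{-3}P^{-2})$, which is \eqref{tail}. Suppose in addition that $\alpha=a/r+\beta$ has level at most $Z\leq B$. Then
$$
\left|\frac{c\cdot a}{r}-c_0\right|\leq\frac{1}{tP^2}+\frac{2Z}{rP^2}<\frac1r.
$$
Hence $c\cdot a=rc_0$ and $|c\cdot\beta|\leq 1/(tP^2)$. For given $c$ and $r$ there are at most $r(c_1,c_2,r)$ choices of $a\bmod r$, and $\beta$ lies in a set of area $O(Z/(rB^2tP^2|c|))$. Summing over $r\leq Z$ and $c$, we see that $\Xi\geq t$ on a subset of $\MM(Z)$ of measure $\lesssim L^2Z^2t^{-2}B^{-4}$. As $t\leq L$ in \eqref{line}, a dyadic summation gives \eqref{local}. This proves Lemma~\ref{kernel}.

We now establish \eqref{goal2} by dividing $\T^2$ into three parts. On $\MM(LB^{-3\varepsilon})$ we may drop $G$. By Lemma~\ref{major} this part gives $b\,\mathfrak{S}J(W)B^{n-4}$, with an error $\lesssim B^{n-4}L^{3-n/2}$.

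The rest of $\MM(B^{1-\varepsilon})$ is covered by $O(\log B)$ sets $\MM(Z)\setminus\MM(Z/2)$ with $LB^{-3\varepsilon}\leq Z\leq B^{1-\varepsilon}$. By Cauchy's inequality, Lemma~\ref{major} and \eqref{local}, each contributes
$$
\lesssim B^{n-4}Z^{3-n/2}\left(1+LZ^{-1/2}\right)\lesssim B^{n-4}L^{(7-n)/2}.
$$
This is $B^3$ for $n=7$, and $\lesssim B^{79/21}$ for $n=8$. So both of these parts are satisfactory.

Finally we cover $\mathfrak{m}$ by $O(\log B)$ sets $\mathcal{E}_\kappa$ on which $\kappa\leq\kappa(\alpha)<2\kappa$. By Lemma~\ref{weyl} and Proposition~\ref{large} we have $S(\alpha)\ll(B\kappa)^{n/2}$ on $\mathcal{E}_\kappa$, and $\meas\mathcal{E}_\kappa\lesssim\kappa^{-6}$. If $\kappa^6\leq\Omega$ then Cauchy's inequality and \eqref{L2} give
$$
\int_{\mathcal{E}_\kappa}|S(b-G)|\lesssim B^{n/2}\kappa^{n/2-3}\Omega^{-1/2}\leq B^{n/2}\Omega^{n/12-1}.
$$
If $\kappa^6>\Omega$ we put $t=2\kappa^2\Omega^{-1/3}$. Then \eqref{tail} gives
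$$
\int_{\mathcal{E}_\kappa}\Xi\lesssim t\kappa^{-6}+\Omega^{-1}t^{-2}\ll\kappa^{-4}\Omega^{-1/3},
$$
and since $n\leq 8$ we get
$$
\int_{\mathcal{E}_\kappa}|S(b-G)|\lesssim B^{n/2}\kappa^{n/2-4}\Omega^{-1/3}\leq B^{n/2}\Omega^{n/12-1}.
$$
By \eqref{balance} and \eqref{params} this is at most $B^{\theta_n}$. We have proved \eqref{goal2}, and with it Proposition~\ref{approx} and Theorem~\ref{thm1}.

\section{Sharp cuts}\label{sharp}

For $n=7$, Theorem~\ref{thm2} follows on applying Theorem~\ref{thm1} to a fixed non-negative $W$ with $W\geq 1$ on $\mathcal{A}$.

Let $n=8$. For small $\eta>0$, move the faces of $\mathcal{A}$ outwards or inwards by $\eta$. Convolve the indicator function of the resulting box with $\eta^{-8}\prod\phi(y_i/\eta)$, where $\phi\geq 0$ is a fixed smooth function of integral one supported in $[-1,1]$. This gives weights $W_\eta^-\leq\mathbf{1}_{\mathcal{A}}\leq W_\eta^+$ with $\|W_\eta^\pm\|_k\ll\eta^{-k}$, whose Fourier transforms have $L^1$ norm $O(|\log\eta|^8)$.

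Let $W$ be the difference of two such weights with parameters in $[\eta/2,\eta]$. The trivial bound, and Parseval's formula with the Fresnel integral, give
$$
I(v)\ll\min\left\{\eta,\;|\log\eta|^8|F(v)|^{-1/2}\right\}.
$$
The function $|F|^{-1/2}$ is homogeneous of degree $-4$, and it is integrable on the unit circle because $F$ has simple roots. Splitting the integral at $|v|=\eta^{-1/4}$ we get $J(W)\ll\eta^{1/3}$. So $J(W_\eta^+)$ and $J(W_\eta^-)$ have a common limit $J(\mathcal{A})$ as $\eta\to 0$, and they differ from it by $O(\eta^{1/3})$.

Since $N(W_\eta^-;B)\leq N(B)\leq N(W_\eta^+;B)$, Theorem~\ref{thm1} shows that
$$
N(B)=\mathfrak{S}J(\mathcal{A})B^4+O\left(\eta^{1/3}B^4+\eta^{-k}B^{39/10}\right)
$$
for some fixed $k\geq 1$. The choice $\eta=B^{-1/(20k)}$ gives Theorem~\ref{thm2}.

\end{document}
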